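\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathscr{E}}
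\newcommand{\cF}{\mathscr{F}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\bG}{\mathbf{G}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Typical representations via Kirillov's character formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field, with $p$ arbitrary. We prove Kirillov's character formula for all irreducible representations of $G$: on a neighbourhood of the identity which does not depend on the representation, the character is a combination, with bounded coefficients, of the Fourier transforms of the orbits having one given semisimple part. The same holds about every compact semisimple element. We deduce branching rules to one fixed compact open subgroup, and the unicity of types up to bounded ambiguity. For every inertial class, cuspidal or not, the typical representations of a maximal compact subgroup all arise from a single character by conjugation and induction, and their number is bounded in terms of $G$ alone.
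\end{abstract}
\maketitle

\section{Introduction}

The theory of types studies a reductive $p$-adic group $G=\bG(F)$ through the restrictions of its representations to compact open subgroups. An irreducible representation $\tau$ of such a subgroup $K$ is \emph{typical} for an inertial class $\fs$ if every irreducible representation of $G$ containing $\tau$ has inertial support $\fs$ \cite{BK98}. The \emph{unicity of types} predicts that typical representations are scarce: when $K$ is maximal, each should be a component of some $\Ind_{{}^gJ}^K{}^g\lambda$, for a single type $(J,\lambda)$ attached to $\fs$.

Results of this kind are known for $\mathrm{GL}_2$ \cite{Hen02}, for several families of supercuspidal representations \cite{Pas05,Lat17,Lat18,LN19a}, and for certain non-cuspidal classes of general linear and classical groups \cite{Nad17,Nad19,MN18}. For the tame supercuspidal representations of J.K.~Yu \cite{Yu01}, P.~Latham and M.~Nevins \cite{LN19b} give two building-theoretic criteria which exclude many components of $\pi|_K$. All of these works start from an explicit construction of types. Literal uniqueness fails \cite{Hen02,LN19a}, and we know of no bound in the literature on the number of typical representations of a general group.

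As is emphasized in \cite{LN19b}, the underlying problem is that of \emph{branching rules}, and complete branching rules are known for only a few groups of small rank. In this paper we describe the characters of all irreducible representations of $G$ on compact elements, and apply this description to both problems. The field $F$ is any finite extension of $\mathbb{Q}_p$, and $\bG$ is any connected reductive $F$-group. We make no tameness assumption and use no construction of supercuspidal representations.

Identify the Lie algebra $\fg$ with its dual. For a semisimple element $s\in G$, let $G_s$ be its connected centralizer. For a semisimple element $\Gamma\in\fg$, let $\cO_s(\Gamma)$ be the set of $G_s$-orbits in $\fg_s$ whose semisimple parts are $G$-conjugate to $\Gamma$; its cardinality is bounded independently of $\Gamma$. Write $\mu_O$ for the symplectic measure on an orbit $O$, and $\Theta_\pi$ for the character of $\pi$.

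\begin{maintheorem}[see Section~\ref{sec:character}]\label{thm:A}
Let $\Sigma$ be a finite set of compact semisimple elements of $G$, with $1\in\Sigma$. There exist a lattice $L\subset\fg$ and a constant $C$ with the following property. For every irreducible representation $\pi$ of $G$, there is a semisimple element $\Gamma\in\fg$ such that
\begin{equation}\label{eq:main}
\Theta_\pi(s\exp Y)=\sum_{O\in\cO_s(\Gamma)}c_O(\pi,s)\,\hat\mu_O(Y),\qquad |c_O(\pi,s)|\leq C,
\end{equation}
for all $s\in\Sigma$ and all regular semisimple $Y\in L\cap\fg_s$. Moreover, the coefficients $c_O(\pi,1)$ may be taken from a finite set which is independent of $\pi$.
\end{maintheorem}

The point is that neither $L$ nor $C$ depends on $\pi$. When $s=1$ and $\Gamma$ is regular there is a single term, as in W.~Rossmann's formula for real groups \cite{Ros78}. The expansion of R.~Howe and Harish-Chandra \cite{How74,HC99} has $\Gamma=0$, and holds on a neighbourhood which shrinks as the depth of $\pi$ grows; see \cite{DeB02,AK07} for its size. Formulae with $\Gamma\neq0$ were found for tame supercuspidal representations by F.~Murnaghan \cite{Mur96} and by J.~Adler and S.~DeBacker \cite{AD04}. The shape of \eqref{eq:main} is due to J.-L.~Kim and Murnaghan \cite{KM03,KM06}, whose expansions were extended to $s\neq1$ by L.~Spice \cite{Spi18,Spi21}. These are the closest earlier results. They require tameness hypotheses, and their general expansions are established on neighbourhoods depending on $\pi$.

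For a small enough lattice $L$, with dual lattice $L^*$, Howe's orbit method \cite{How77a} attaches to each irreducible representation $\tau$ of $\exp L$ a coset $X_\tau+L^*$, up to conjugacy. Write $[\pi:\tau]$ for the multiplicity of $\tau$ in $\pi$.

\begin{maintheorem}[see Section~\ref{sec:branching}]\label{thm:B}
\leavevmode
\begin{enumerate}[(i)]
\item There is a lattice $L$ such that, for all irreducible representations $\pi$ of $G$ and $\tau$ of $\exp L$, in the notation of Theorem~\ref{thm:A},
\[[\pi:\tau]=\dim\tau\sum_{O\in\cO_1(\Gamma)}c_O(\pi,1)\,\mu_O(X_\tau+L^*).\]
\item For each compact open subgroup $K$ there is a constant $C$ such that, for all irreducible representations $\pi$ of $G$ and $\tau$ of $K$, one has $[\pi:\tau]\leq C\dim\tau/\dim\tau_0$, where $\tau_0$ is a component of $\pi|_K$ of least dimension.
\end{enumerate}
\end{maintheorem}

Our last result is the unicity of types, up to bounded ambiguity, for every inertial class.

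\begin{maintheorem}[see Section~\ref{sec:unicity}]\label{thm:C}
Let $K$ be a compact open subgroup of $G$. There exist a constant $C$ and a finite set $\cF\subset G$ such that, for every inertial class $\fs$, there is a character $\theta$ of a compact open subgroup $J$ with the following properties.
\begin{enumerate}[(i)]
\item Every irreducible representation of inertial support $\fs$ contains $\theta$, with multiplicity at most $C$.
\item The irreducible representations containing $\theta$ lie in at most $C$ inertial classes.
\item If $(K,\tau)$ is $\fs$-typical, then for some $g\in\cF$ one has ${}^gJ\subset K$ and $\tau\subset\Ind_{{}^gJ}^K{}^g\theta$.
\end{enumerate}
In particular, $K$ has at most $C|\cF|$ representations which are $\fs$-typical.
\end{maintheorem}

Part (iii) has the form of \cite[Conjecture 6.1]{LN19b}, with Yu's type replaced by $(J,\theta)$. By (i) and (ii), this pair is a type up to bounded error. It need not be a type, and so we do not decide that conjecture in its exact form. Our constants are not effective, and we do not treat fields of positive characteristic.

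The proofs combine three ideas. First, we show that an invariant distribution on $\fg$ is determined, at a fixed scale, by its values on cosets lying near finitely many Cartan subalgebras. This sharpens the argument behind Howe's finiteness theorem \cite{How74,HC99}. Second, on a coset near $\Gamma$, we express the Fourier transform of a character through traces on the eigenspace of a character $\theta$ of a group $J$. The pair $(J,\theta)$ imitates Yu's construction, but $J$ is shrunk by a bounded amount, and this removes all need for genericity or tameness. Irreducibility forces all the elements $\Gamma$ which occur to be nearly conjugate, and the expansion follows. Testing characters against such pairs goes back to \cite{How77b,KM03}; see \cite{LS26} for a recent use of congruence characters without tameness. Third, the expansion compares the eigenspaces of $\theta$ at different levels. J.~Bernstein's proof of uniform admissibility \cite{Ber74} gives a comparison in the opposite direction, and together these bound the dimensions.

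Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:distributions} contains background on invariant distributions. We carry out the reduction to Cartan subalgebras in Section~\ref{sec:reduction} and construct the pairs $(J,\theta)$ in Section~\ref{sec:data}. Section~\ref{sec:expansions} gives a general criterion for the existence of an expansion, which we apply to characters in Section~\ref{sec:character}. Branching rules and typical representations occupy Sections~\ref{sec:branching} and~\ref{sec:unicity}.

\section{Notation}\label{sec:notation}

Let $\fo$ be the ring of integers of $F$, $\varpi$ a uniformizer and $q$ the residue cardinality. The absolute value, with $|\varpi|=q^{-1}$, is extended to $\bar F$. Fix a character $\psi$ of $F$ which is trivial on $\fo$ but not on $\varpi^{-1}\fo$. Representations are smooth and complex. An element of $G$ is \emph{compact} if it lies in a compact subgroup. We write $\avg$ for a mean with respect to Haar measure. The letter $C$ denotes a constant which may change from line to line.

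Fix an embedding $\bG\subset\mathbf{GL}_N$ and a non-degenerate invariant symmetric bilinear form $B$ on $\fg$. We abbreviate $\mathrm{Ad}(g)X$ to $gX$. Lattices are $\fo$-lattices. A subspace on which $B$ is non-degenerate carries its self-dual measure, and a lattice $\fa$ in it has the dual lattice $\fa^*=\{X\mid B(X,\fa)\subset\fo\}$, taken in the same subspace.

By a \emph{subgroup of maximal rank} we mean the group of $F$-points of a connected reductive $F$-subgroup containing a maximal torus. The form $B$ is non-degenerate on its Lie algebra, so whatever we prove for $G$ applies to it. The groups $G_s$ are examples. So are the centralizers of semisimple elements of $\fg$, which are connected \cite{Ste75}.

A \emph{frame} is a finite union $\cC$ of Cartan subalgebras which includes a conjugate of every Cartan subalgebra. The nilpotent part of an element can be conjugated arbitrarily close to $0$ within the centralizer of the semisimple part, so every orbit meets $\cC+\Lambda$, for every lattice $\Lambda$.

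Let $\fb$ be a lattice in an $F$-vector space. A \emph{perturbation of the identity} on a coset $x_0+\fb$ is a map $x\mapsto x+\eta(x)$, where $\eta\colon x_0+\fb\to p\fb$ is analytic and $\eta(x)-\eta(x')\in p\varpi^j\fb$ whenever $x-x'\in\varpi^j\fb$. By the contraction principle, such a map is an analytic automorphism of $x_0+\fb$. It permutes the cosets of each $\varpi^j\fb$, and hence preserves measure.

Let $\cU$ be the set of $Y\in\fg$ whose eigenvalues on $\bar F^N$ have absolute value at most $|p|^2$. The map $Y\mapsto e^Y$ is an equivariant open embedding of $\cU$ into $G$. Put $L_0=\fg\cap p^2\mathrm{M}_N(\fo)$, and call a lattice $\fa$ \emph{small} if $\fa\subset L_0$ and $[\fa,\fa]\subset p^2\fa$. The terms of degree $k$ in the Campbell--Hausdorff series have coefficients in $p^{1-k}\mathbb{Z}_p$. For small $\fa$, this has the following standard consequences. The set $\exp\fa$ is a compact open subgroup, $\exp$ carries Haar measure to Haar measure, and $\exp(Y+\varpi^j\fa)=e^Y\exp(\varpi^j\fa)$ for $Y\in\fa$ and $j\geq0$. If $B(X,[\fa,\fa])\subset p\fo$, then $e^Y\mapsto\psi(B(X,Y))$ is a character of $\exp\fa$. If $\fa=\fa_1\oplus\fa_2\oplus\fa_3$, then $Y_1+Y_2+Y_3\mapsto\log(e^{Y_1}e^{Y_2}e^{Y_3})$ is a perturbation of the identity on $\fa$.

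\section{Invariant distributions}\label{sec:distributions}

\subsection{Orbital integrals}
For a distribution $T$ on $\fg$ and a compact open set $E$, we write $T(E)$ for $T(1_E)$. The space of compactly supported functions invariant under a lattice $\Lambda$ is $C_c(\fg/\Lambda)$.

The tangent space $\fg/\fg_X$ to an orbit $O$ at $X$ has the symplectic form $B(X,[-,-])$, and hence a self-dual measure. This defines an invariant measure $\mu_O$, which is a Radon measure on $\fg$ \cite{Rao72}. Its Fourier transform is the generalized function $\hat\mu_O(Y)=\int\psi(B(X,Y))\,d\mu_O(X)$. There are finitely many nilpotent orbits.

\begin{theorem}[{Harish-Chandra \cite[Theorems 4.4, 5.11, 16.3]{HC99}}]\label{thm:HC}
\leavevmode
\begin{enumerate}[(i)]
\item Each $\hat\mu_O$, and the character of each irreducible representation, is a locally integrable function which is locally constant on the regular semisimple set.
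\item For each compact set $\omega\subset\fg$, there is a lattice $\Lambda$ such that every invariant distribution supported in the closure of $G\omega$ agrees on $C_c(\fg/\Lambda)$ with a linear combination of nilpotent orbital integrals.
\item The nilpotent orbital integrals are linearly independent on $C_c(\fg/\Lambda)$, for every lattice $\Lambda$.
\end{enumerate}
\end{theorem}

\subsection{Eigenvalues}
For $X,X'\in\fg$, let $\dist(X,X')$ be the minimum of $\max_i|\lambda_i-\lambda_i'|$ over all orderings of their eigenvalues $\lambda_i,\lambda_i'$ on $\bar F^N$. Define $\dist_{\ad}$ in the same way from the adjoint representation. Both functions satisfy the ultrametric inequality, and their balls of positive radius are open, closed and $G$-invariant. The following is an ultrametric form of the Bauer--Fike theorem.

\begin{lemma}\label{lem:eigen}
Fix a frame $\cC$ and a norm on $\fg$. There is a constant $C$ such that $\dist(X,X+E)\leq C\|E\|$ for all $X\in\cC$ and $E\in\fg$. The same holds for $\dist_{\ad}$.
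\end{lemma}

\begin{proof}
Diagonalize a Cartan subalgebra in $\cC$ containing $X$, and let $\delta$ be the largest absolute value of an entry of $E$ in this basis. For $a\in\bar F$ and $r>\delta$, give $\bar F(z)$ the Gauss absolute value for which $|z-\lambda|=\max(r,|a-\lambda|)$. The entries of $(z-X)^{-1}E$ have absolute value less than $1$, so $|\det(z-X-E)|=|\det(z-X)|$. Letting $r$ vary, we find that the two polynomials have equally many roots in every closed disc of radius $\delta$.
\end{proof}

\subsection{Descent}
Let $\Gamma\in\fg$ be semisimple, with centralizer $M$. Write $\fg=\fm\oplus\fq$ with $\fq=[\Gamma,\fg]$, and put
\[\Delta(\Gamma)=|\det(\ad\Gamma|\fq)|^{1/2},\qquad \fm_\Gamma=\{Y\in\fm\mid\det(\ad(\Gamma+Y)|\fq)\neq0\}.\]
The map $(g,Y)\mapsto g(\Gamma+Y)$ is a submersion $G\times\fm_\Gamma\to\fg$. An invariant distribution $T$, regarded as a generalized function, therefore has a restriction $T(\Gamma+Y)$. We define the $M$-invariant distribution $T_\Gamma$ on $\fm_\Gamma$ by
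\[T_\Gamma(Y)=|\det(\ad(\Gamma+Y)|\fq)|^{1/2}\,T(\Gamma+Y).\]
With this normalization,
\begin{equation}\label{eq:orbit-descent}
(\mu_O)_\Gamma=\sum_{O'}\mu_{O'},
\end{equation}
where $O'$ runs over the $M$-orbits in $\fm_\Gamma$ with $\Gamma+O'\subset O$. Indeed, in the coordinates $(A,Y)\mapsto e^A(\Gamma+Y)$, with $A\in\fq$, the Haar measure of $\fg$ acquires the factor $|\det(\ad(\Gamma+Y)|\fq)|$ at $A=0$, and the symplectic measure acquires its square root.

For $Z\in\fq$, let $A(Z)\in\fq$ be the solution of $[A(Z),\Gamma]=Z$.

\begin{lemma}\label{lem:chart}
Let $\fb=\fb_\fm\oplus\fb_\fq$ be a lattice, $Y_0\in\fm$ and $j\geq2$. Suppose that
\[A(\fb_\fq)\subset L_0\quad\text{and}\quad[A(\fb_\fq),\fb+\fo Y_0]\subset p^j\fb.\]
Then $\Phi(Y+Z)=e^{A(Z)}(\Gamma+Y)-\Gamma$, for $Y\in Y_0+\fb_\fm$ and $Z\in\fb_\fq$, is a perturbation of the identity on $Y_0+\fb$, and is the identity modulo $p^{j-1}\fb$. Moreover $Y_0+\fb_\fm\subset\fm_\Gamma$, and for every invariant $T$ and $f\in C_c^\infty(\Gamma+Y_0+\fb)$,
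\[T(f)=\Delta(\Gamma)^{-1}T_\Gamma(\varphi),\qquad\varphi(Y)=\int_{\fb_\fq}f(\Gamma+\Phi(Y+Z))\,dZ,\]
where $\varphi$ is taken to be zero outside $Y_0+\fb_\fm$.
\end{lemma}

\begin{proof}
We have
\[\Phi(Y+Z)=Y+Z+\sum_{k\geq1}(\ad A(Z))^k\Big(\frac{Y}{k!}+\frac{Z}{(k+1)!}\Big).\]
The $k$th term comes from a multilinear map with values in $p^{(j-1)k}\fb$, which gives the first assertion. For $Y\in Y_0+\fb_\fm$, the operator $\ad Y$ maps $A(\fb_\fq)$ into $p\fb_\fq$. Thus $\ad(\Gamma+Y)$, like $\ad\Gamma$, maps $A(\fb_\fq)$ onto $\fb_\fq$, and its determinant on $\fq$ has absolute value $\Delta(\Gamma)^2$. Finally, pull back $T$ along the submersion
\[(g,Y,Z)\mapsto g(\Gamma+\Phi(Y+Z))=ge^{A(Z)}(\Gamma+Y).\]
The two expressions show that $T(\Gamma+\Phi(Y+Z))=T(\Gamma+Y)$ as generalized functions. Since $\Phi$ preserves measure, the formula follows.
\end{proof}

Call $(\Gamma,\fb)$ a \emph{chart} if these hypotheses hold with $Y_0=0$ and $j=2$. For given $\Gamma$, every sufficiently small multiple of a lattice $\fb_\fm\oplus\fb_\fq$ gives a chart. If $(\gamma,\fb)$ is a chart, then so is $(\varpi^{-r}\gamma,\varpi^{-r}\fb)$ for each integer $r$, with the same set of conjugating elements $e^{A(Z)}$.

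\section{Reduction to Cartan subalgebras}\label{sec:reduction}

Say that $f,f'\in C_c^\infty(\fg)$ are \emph{equivalent}, and write $f\sim f'$, if $T(f)=T(f')$ for every invariant distribution $T$.

\begin{theorem}\label{thm:reduction}
Let $\cC$ be a frame and $\Lambda$ a lattice. There exist lattices $\Lambda_1,\Lambda_2\supset\Lambda$ such that, for every $X\in\fg$, the function $1_{X+\Lambda_1}$ is equivalent to a linear combination, with non-negative coefficients, of functions $1_{X'+\Lambda}$ with $X'\in\cC+\Lambda_2$.
\end{theorem}

Call a family of compact open sets \emph{reducible} if there are lattices $\Lambda'\subset\Lambda''$ such that the characteristic function of each member is equivalent to a non-negative combination of functions $1_{X'+\Lambda'}$ with $X'\in\cC+\Lambda''$. Conjugating by finitely many elements and subdividing cosets shows that this does not depend on the frame. Finite families are reducible, as are finite unions of reducible families. Dilations preserve both $\cC$ and equivalence. Hence the theorem is equivalent to the reducibility of the family of all cosets of one lattice, and also to the same statement for every lattice.

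We argue by induction on $\dim\fg$. Since every Cartan subalgebra contains the centre, we may split off the centre and assume that $\bG$ is semisimple. Fix a maximal split torus $S$, a minimal parabolic subgroup $P_0\supset S$, and a special vertex $x$ in the apartment of $S$, so that $G=G_xP_0$. We work with the Moy--Prasad lattice $\Lambda=\fg_{x,0}$, which is $G_x$-stable and is the sum of its intersections with the weight spaces of $S$. Let $\|\cdot\|$ be the norm with unit ball $\Lambda$ and non-zero values in $q^{\mathbb Z}$.

The first lemma is Howe's argument, as adapted to general groups in \cite{HC99}.

\begin{lemma}\label{lem:howe}
Let $U$ be nilpotent with $\|U\|=1$. If $E$ is sufficiently small, $r$ is sufficiently large and $X=\varpi^{-r}(U+E)$, then $1_{X+\Lambda}$ is equivalent to a non-negative combination of functions $1_{X'+\Lambda}$ with $\|X'\|<\|X\|$.
\end{lemma}

\begin{proof}
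The sum $\fn$ of the positive weight spaces of an $\mathfrak{sl}_2$-triple through $U$ is the nilradical of a parabolic subalgebra, and $U\in\fn\subset[\fg,U]$. After conjugating by $G_x$, we may assume that $\fn$ is the sum of the positive weight spaces of a cocharacter $\lambda$ of $S$. Put $a=\lambda(\varpi)$ and $\Lambda^+=\Lambda+a^{-1}\Lambda$. Then $\|aU\|<1$ and $\Lambda^+\subset\Lambda+\fn$, so $\Lambda^+/\Lambda$ has a finite set of representatives of the form $[A_i,U]$.

For $E$ small and $r$ large, $\exp(\varpi^rA_i)$ preserves $\Lambda$ and carries $X$ into $X+[A_i,U]+\Lambda$. Thus all cosets of $\Lambda$ in $X+\Lambda^+$ are conjugate, and
\[[\Lambda^+:\Lambda]\,1_{X+\Lambda}\sim1_{X+\Lambda^+}\sim1_{aX+a\Lambda+\Lambda}.\]
The last function is $\Lambda$-invariant, and its support consists of elements of norm less than $q^r$.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $(\gamma,\fb)$ be a chart with $\gamma\neq0$. There is an integer $k\geq0$ such that, for each $j$, the cosets of $\varpi^j\fb$ contained in $\varpi^{-r}(\gamma+\varpi^k\fb)$, as $r$ ranges over all sufficiently large integers, form a reducible family.
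\end{lemma}

\begin{proof}
Let $\cC_M$ be a frame in the centralizer $\fm$ of $\gamma$. Choose $\varepsilon>0$ so small that $W=\{Y\in\fm\mid\dist(Y,0)\leq\varepsilon\}$ satisfies $W\subset\fm_\gamma$ and $W\cap\cC_M\subset\fb_\fm$. By Lemma~\ref{lem:eigen}, we may choose $k$ so that each coset of $\varpi^k\fb_\fm$ meeting $\cC_M$ either lies in $W\cap\fb_\fm$ or is disjoint from $W$. In particular $\varpi^k\fb_\fm\subset W$.

Put $\Gamma=\varpi^{-r}\gamma$. Lemma~\ref{lem:chart} shows that, for $Y+Z\in\varpi^{-r}\fb$ and $i\geq-r$,
\begin{equation}\label{eq:coset}
T(\Gamma+\Phi(Y+Z)+\varpi^i\fb)=\Delta(\Gamma)^{-1}\vol(\varpi^i\fb_\fq)\,T_\Gamma(Y+\varpi^i\fb_\fm).
\end{equation}
A coset in our family has this form with $i=j$ and $Y+\varpi^j\fb_\fm\subset\varpi^{-r}W$. On the right we may therefore replace $T_\Gamma$ by $T'=1_{\varpi^{-r}W}T_\Gamma$, which is an invariant distribution on all of $\fm$.

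By induction, there is a $c\geq0$, independent of $r$ and $Y$, such that $T'(Y+\varpi^j\fb_\fm)$ is a combination of values $T'(Y'+\varpi^{j+c}\fb_\fm)$ with $Y'\in\cC_M+\varpi^{j-c}\fb_\fm$. The coefficients are non-negative and independent of $T$. If $r\geq k-j+c$, each of these cosets is either disjoint from $\varpi^{-r}W$, and contributes nothing, or lies in $\varpi^{-r}(W\cap\fb_\fm)$. In the latter case \eqref{eq:coset}, with $Z=0$, identifies its value with a positive multiple of $T(\Gamma+Y'+\varpi^{j+c}\fb)$. As $\Gamma+Y'\in\cC_M+\varpi^{j-c}\fb$, the family is reducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
The nilpotent elements of norm $1$ form a compact set. Applying Lemma~\ref{lem:howe} repeatedly, we reduce to finitely many cosets of $\Lambda$, together with those meeting $\varpi^{-r}\omega$ for large $r$, where $\omega$ is a compact set without nilpotent elements. Every element of $\omega$ has conjugates arbitrarily close to its semisimple part. So $\omega$ is covered by finitely many conjugates of the sets $\gamma+\varpi^k\fb$ of Lemma~\ref{lem:cone}. After conjugating and subdividing the remaining cosets, that lemma applies to all but finitely many of them.
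\end{proof}

\section{Data and their characters}\label{sec:data}

To obtain uniform statements, we work with sequences of semisimple elements.

\subsection{Data}
Let $\Gamma\in\fg$ be semisimple, and let $0=R_0<R_1<\dots<R_\ell$ be the absolute values of the eigenvalues of $\ad\Gamma$. Grouping the eigenspaces accordingly gives an orthogonal, $M$-stable decomposition
\[\fg=\fq^0\oplus\fq^1\oplus\dots\oplus\fq^\ell,\qquad\fq^0=\fm,\]
defined over $F$, which we call the \emph{shape} of $\Gamma$. The ultrametric inequality gives
\begin{equation}\label{eq:brackets}
[\fq^i,\fq^j]\subset\fq^j\quad(i<j),\qquad[\fq^j,\fq^j]\subset\fq^0\oplus\dots\oplus\fq^j.
\end{equation}
The elements of a Cartan subalgebra have only finitely many shapes.

\begin{definition}\label{def:datum}
A \emph{datum} in $\fg$ is a sequence $(\Gamma_n)_{n\in I}$ of semisimple elements, indexed by an infinite set of positive integers, such that:
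\begin{enumerate}[(i)]
\item all $\Gamma_n$ have the same shape, and hence the same centralizer $M$;
\item if $\ell>0$, then $R_1(\Gamma_n)\to\infty$; and
\item for any two weights $\lambda,\lambda'$ of the centre $\fz(\fm)$ on $\bar F^N$, the sequence $|\lambda(\Gamma_n)-\lambda'(\Gamma_n)|$ is bounded or tends to infinity.
\end{enumerate}
\end{definition}

Given a datum, the words \emph{fixed}, \emph{bounded} and \emph{constant} mean independent of $n$ and of any representation or distribution under discussion. A statement holds \emph{eventually} if it holds for all $n$ beyond a fixed threshold.

\begin{lemma}\label{lem:extract}
Suppose that the sequence $X_n$ stays at bounded distance from a Cartan subalgebra $\ft$. Along a subsequence, there is a datum $(\Gamma_n)$ in $\ft$ with $X_n-\Gamma_n$ bounded.
\end{lemma}

\begin{proof}
We may assume that $X_n\in\ft$ and that, for each root $\alpha$, the sequence $|\alpha(X_n)|$ is bounded or tends to infinity. Let $\fz\subset\ft$ be the common kernel of the bounded roots, and let $\Gamma_n$ be the image of $X_n$ under a fixed projection onto $\fz$. The bounded roots define a norm on $\ft/\fz$, so $X_n-\Gamma_n$ is bounded. This gives (ii), and a further subsequence satisfies (i) and (iii).
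\end{proof}

\subsection{The pairs $(J_m,\theta_n)$}
Fix a datum, omitting the finitely many terms with $R_1<1$. Choose fixed lattices $L^i\subset\fq^i$. Put $t_0=1$, and for $i\geq1$ let $t_i$ be the power of $\varpi$ with $q^{-2}<R_i|t_i|^2\leq1$. Thus $|t_i|$ is non-increasing in $i$, and $t_1\to0$ as $n\to\infty$. Suppressing $n$ from the notation, set
\[\fj=\bigoplus_it_iL^i,\qquad\fj_m=\varpi^m\fj.\]
These lattices are modelled on Yu's groups $G^0_{x,0+}G^1_{x,s_0+}\cdots G^d_{x,s_{d-1}+}$.

\begin{lemma}\label{lem:estimates}
There is an integer $c\geq0$, depending only on the shape and on the $L^i$, such that:
\begin{enumerate}[(i)]
\item $[\fj,\fj]\subset\fj_{-c}$ and $[\fj\cap\fq,\fj\cap\fq]\subset t_1\fj_{-c}$;
\item $\varpi^c(\fj^*\cap\fq)\subset[\Gamma_n,\fj]\subset\varpi^{-c}\fj^*$.
\end{enumerate}
Moreover, $\vol(\fj^*\cap\fq)/\Delta(\Gamma_n)$ takes finitely many values, all algebraic.
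\end{lemma}

\begin{proof}
By \eqref{eq:brackets}, $[t_iL^i,t_jL^j]\subset t_i\fj_{-c}$ for $i\leq j$, which gives (i). The $\ad\Gamma_n$ are diagonal in a basis of $\fg\otimes\bar F$ depending only on the shape, since $\Gamma_n\in\fz(\fm)$. Hence $t_i^2\ad\Gamma_n$ and its inverse are bounded on $\fq^i$ for $i\geq1$, which gives (ii). Finally, $R_i|t_i|^2$ lies in the value group of a fixed finite extension of $F$.
\end{proof}

It follows that, for $m$ large in terms of the shape and the $L^i$, the lattice $\fj_m$ is small and $B(\Gamma_n,[\fj_m,\fj_m])\subset p\fo$. For such $m$, which are the only ones for which we use this notation, we obtain a group and a character of it:
\[J_m=\exp\fj_m,\qquad\theta_n(e^Y)=\psi(B(\Gamma_n,Y)).\]
For fixed $m$, the product $\vol(J_m)\Delta(\Gamma_n)$ is bounded above and below. For an irreducible representation $\pi$, let $V_\pi(m)$ be the subspace on which $J_m$ acts by $\theta_n$, and let $d_\pi(m)$ be its dimension. These spaces increase with $m$.

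Another choice of the $L^i$ gives groups lying between $J_{m+k}$ and $J_{m-k}$, for a fixed $k$. We may therefore change the $L^i$ when convenient, at the cost of a fixed shift in $m$.

\subsection{Descent along a datum}
For $f\in C_c^\infty(\fg)$ and $Y\in\fm$, put $f^\fm(Y)=\int_\fq f(Y+Z)\,dZ$. Note that a subset of $\fm$ on which the eigenvalues are bounded eventually lies in $\fm_{\Gamma_n}$.

\begin{lemma}\label{lem:descent}
\leavevmode
\begin{enumerate}[(i)]
\item Fix $f\in C_c^\infty(\fg)$. Eventually, every invariant $T$ satisfies
\[T(f(\,\cdot-\Gamma_n))=\Delta(\Gamma_n)^{-1}T_{\Gamma_n}(f^\fm).\]
\item Fix $m\geq0$ and $Y_0\in\fm$. Put $\fb_\fm=p^{-2}\varpi^{-2m-2c}(L^0)^*$ and $\fb=\fb_\fm\oplus(\fj_m^*\cap\fq)$, so that $\fb\supset\fj_m^*$. Eventually, every invariant $T$ satisfies
\[T(\Gamma_n+Y_0+\fb)=v_nT_{\Gamma_n}(Y_0+\fb_\fm),\]
where $v_n$ lies in a fixed finite set of positive algebraic numbers. Eventually, also, every element of $\Gamma_n+\fb$ has the form $e^A(\Gamma_n+Y)$ with $A\in\fj_{-m-c}\cap\fq$ and $Y\in\fb_\fm$.
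\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\fq\neq0$. For (i), apply Lemma~\ref{lem:chart} to a fixed lattice $\fb$ containing the support of $f$, with $j$ so large that $f$ is $p^{j-1}\fb$-invariant. The hypotheses hold eventually, because $(\ad\Gamma_n|\fq)^{-1}\to0$, and then $f\circ\Phi=f$.

For (ii), Lemma~\ref{lem:estimates}(ii) shows that $A(\fb_\fq)\subset\fa:=\fj_{-m-c}\cap\fq$, which eventually lies in $L_0$. From Lemma~\ref{lem:estimates}(i) and the identity $B([A,Z],A')=-B(Z,[A,A'])$, we obtain
\[[\fa,\fj^*]\subset\varpi^{-m-2c}\big((L^0)^*\oplus t_1(\fj^*\cap\fq)\big).\]
Since $t_1\to0$ and $[\fa,\fm]\subset\fq$, eventually $[\fa,\fb+\fo Y_0]\subset p^2\fb$. Lemma~\ref{lem:chart} gives both assertions, with $v_n=\vol(\fb_\fq)/\Delta(\Gamma_n)$.
\end{proof}

\subsection{Intertwining}
Let $(\Gamma'_n)_{n\in I'}$ be a second datum, with $I'\subset I$; we mark the objects attached to it by a prime. Say that it is \emph{linked} to $(\Gamma_n)$ if there is a $g\in G$ with $g\fm=\fm'$ such that $\Gamma'_n-g\Gamma_n$ is bounded on an infinite subset $I''$ of $I'$.

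\begin{lemma}\label{lem:conjugacy}
Let $\omega\subset\fm$ and $\omega'\subset\fm'$ be fixed bounded sets.
\begin{enumerate}[(i)]
\item If $G(\Gamma_n+\omega)$ meets $\Gamma'_n+\omega'$ for infinitely many $n$, then the data are linked.
\item Eventually, every $g\in G$ for which $g(\Gamma_n+\omega)$ meets $\Gamma_n+\omega$ lies in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $g(\Gamma_n+Y)=\Gamma'_n+Y'$ with $Y\in\omega$ and $Y'\in\omega'$. The eigenvalues of $\ad(\Gamma_n+Y)$ are bounded on $\fm$ and tend to infinity on $\fq$, and likewise for the second datum. So eventually $g\fm=\fm'$. The normalizer of $\fm$ contains $M$ with finite index, so such $g$ lie in finitely many cosets $gM$. Projecting onto $\fz(\fm')$ now shows that $\Gamma'_n-g\Gamma_n$ is bounded. This proves (i).

In (ii), it follows that $g$ acts on $\fz(\fm)$ through a fixed finite group, and that the mean $\bar\Gamma$ of the $\langle g\rangle$-orbit of $\Gamma_n$ is at bounded distance from $\Gamma_n$. Eventually the centralizer of $\bar\Gamma$ in $\fg$ is $\fm$, so its centralizer in $G$ is $M$, by connectedness. Since $g$ fixes $\bar\Gamma$, we have $g\in M$.
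\end{proof}

\begin{proposition}\label{prop:link}
Fix $m$ and $m'$. Suppose that, for infinitely many $n$, some irreducible representation contains both $(J_m,\theta_n)$ and $(J'_{m'},\theta'_n)$. Then the data are linked. Moreover, there is a fixed $m''$ such that, for infinitely many $n\in I'$, every representation containing $(J'_{m'},\theta'_n)$ contains $(J_{m''},\theta_n)$.
\end{proposition}

\begin{proof}
By irreducibility, some $h\in G$ intertwines the two characters: ${}^h\theta_n=\theta'_n$ on $\exp(h\fj_m\cap\fj'_{m'})$. By duality, this means that
\begin{equation}\label{eq:intertwine}
h(\Gamma_n+\fj_m^*)\cap(\Gamma'_n+(\fj'_{m'})^*)\neq\emptyset.
\end{equation}
By Lemmas~\ref{lem:descent}(ii) and~\ref{lem:conjugacy}(i), the data are linked, say by $g$ on $I''$. Eventually on $I''$, the elements $g\Gamma_n$ and $\Gamma'_n$ of $\fz(\fm')$ have the same shape and the same $R_i$. Thus, for a fixed large $m''$, we have ${}^gJ_{m''}\subset J'_{m'}$ and ${}^g\theta_n=\theta'_n$ on this subgroup.
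\end{proof}

\section{Expansions of invariant distributions}\label{sec:expansions}

Fix a datum $(\Gamma_n)_{n\in I}$ in $\fg$, a subgroup $H$ of maximal rank, a frame $\cC$ in $\fh$ and a lattice $\Lambda\subset\fh$. A datum $(\Gamma'_n)$ in $\fg$ which lies in $\cC$ is also a datum in $\fh$, with centralizer $\fl=\fh\cap\fm'$. In this section, descent is taken in $\fh$. For each $n$, let $\cT_n$ be a set of $H$-invariant distributions on $\fh$. We assume the following.

\begin{enumerate}
\item[(H)] Suppose that $(\Gamma'_n)_{n\in I'}$ is a datum in $\fg$ lying in $\cC$, with $I'\subset I$, and that $\varphi\in C_c(\fl/\Lambda\cap\fl)$. If for each $n\in I'$ some $T\in\cT_n$ has $T_{\Gamma'_n}(\varphi)\neq0$, then $(\Gamma'_n)$ is linked to $(\Gamma_n)$.
\end{enumerate}

There are finitely many cosets $gM\subset G$ such that $g\fm$ contains one of the Cartan subalgebras of $\cC$. Let $\cE$ be a set of representatives for them, so that $G\Gamma_n\cap\cC=\cE\Gamma_n$. Let $\cE_0\subset\cE$ represent the double cosets $HgM$ meeting $\cE$. The set $\cO_H(\Gamma_n)$ of $H$-orbits in $\fh$ with semisimple part in $G\Gamma_n$ consists of the distinct orbits
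\[O(g,N)=H(g\Gamma_n+N),\]
where $g\in\cE_0$ and $N$ is a nilpotent orbit of $H\cap{}^gM$ in $\fl_g=\fh\cap g\fm$.

\begin{theorem}\label{thm:expansion}
Assume {\rm(H)}. There are a fixed lattice $\Lambda'\subset\fh$ and fixed functions $\varphi_{g,N}\in C_c(\fl_g/\Lambda\cap\fl_g)$ such that eventually, for all $T\in\cT_n$,
\[T=\sum_{g,N}T_{g\Gamma_n}(\varphi_{g,N})\,\mu_{O(g,N)}\quad\text{on }C_c(\fh/\Lambda').\]
\end{theorem}

The measures $\mu_{O(g,N)}$ satisfy (H), by \eqref{eq:orbit-descent} and Lemma~\ref{lem:conjugacy}(i). Since (H) passes to unions and linear spans, we may assume that $\cT_n$ is a vector space containing them. By Lemma~\ref{lem:conjugacy}(ii), if $Y$ lies in a fixed bounded subset of $\fl_g$ and $g\Gamma_n+Y$ lies in one of these orbits, then eventually $Y$ must be nilpotent. Hence, for $g,g'\in\cE_0$ and fixed $\varphi\in C_c^\infty(\fl_g)$, eventually
\begin{equation}\label{eq:diagonal}
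(\mu_{O(g',N)})_{g\Gamma_n}(\varphi)=\begin{cases}\mu_N(\varphi)&\text{if }g=g',\\0&\text{otherwise.}\end{cases}
\end{equation}
We prove the theorem after two lemmas.

\begin{lemma}\label{lem:support}
For each lattice $\Lambda_2\subset\fh$, there is a fixed lattice $\Lambda_3\supset\Lambda$ such that eventually the following holds. If $T\in\cT_n$, $X\in\cC+\Lambda_2$ and $T(X+\Lambda)\neq0$, then $X\in\cE\Gamma_n+\Lambda_3$.
\end{lemma}

\begin{proof}
Otherwise there are, along a subsequence, $T_n\in\cT_n$ and $X_n\in\cC+\Lambda_2$ such that $T_n(X_n+\Lambda)\neq0$ and the distance from $X_n$ to $\cE\Gamma_n$ tends to infinity. By Lemma~\ref{lem:extract}, we may assume that $X_n+\Lambda=\Gamma'_n+Y+\Lambda$, for a datum $(\Gamma'_n)$ lying in $\cC$ and a fixed $Y\in\fh$. By Lemma~\ref{lem:descent}(i), eventually $(T_n)_{\Gamma'_n}$ is non-zero on $(1_{Y+\Lambda})^\fl$. So the data are linked by some $g$. As $g\fm=\fm'$, we have $g\in\cE M$, which is a contradiction.
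\end{proof}

\begin{lemma}\label{lem:nilpotent}
Let $g\in\cE$. There is a fixed lattice $\Lambda_g\supset\Lambda\cap\fl_g$ in $\fl_g$ with the following property. If $\varphi\in C_c(\fl_g/\Lambda_g)$ is killed by all nilpotent orbital integrals, then eventually $T_{g\Gamma_n}(\varphi)=0$ for all $T\in\cT_n$.
\end{lemma}

\begin{proof}
Take $\Lambda_1,\Lambda_2$ from Theorem~\ref{thm:reduction}, and then $\Lambda_3$ from Lemma~\ref{lem:support}. By Lemma~\ref{lem:eigen}, there is a $b>0$ with $\dist(X,X+E)\leq b$ for $X\in\cC$ and $E\in\Lambda_2+\Lambda_3$. Put
\[W_n=\{X\in\fh\mid\dist(X,\Gamma_n)\leq b\},\qquad\tilde T=1_{W_n}T.\]
Each coset of $\Lambda$ in $\cC+\Lambda_2$ is either contained in $W_n$ or disjoint from it, and eventually $T$ vanishes on those of the second kind. So $T$ and $\tilde T$ agree on all such cosets. Since both are invariant, they agree on $C_c(\fh/\Lambda_1)$.

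Let $b'\geq b$ bound those sequences in Definition~\ref{def:datum}(iii) which are bounded, and put $W'=\{Y\in\fl_g\mid\dist(Y,0)\leq b'\}$. This set is open, closed and invariant, and each of its orbits meets a fixed compact set. Choose $\Lambda_g$ by applying Theorem~\ref{thm:HC}(ii) to that compact set, and enlarge it to contain the orthogonal projection of $\Lambda_1$.

Let $\varphi$ be as in the statement. Then $\varphi=f^{\fl_g}$ for some $f\in C_c(\fh/\Lambda_1)$, so Lemma~\ref{lem:descent}(i) gives $T_{g\Gamma_n}(\varphi)=\tilde T_{g\Gamma_n}(\varphi)$ eventually. Suppose that $Y$ is in the support of $\varphi$ and $g\Gamma_n+Y\in W_n$. Each eigenvalue $y$ of $Y$ satisfies $|y+\lambda(\Gamma_n)-\lambda'(\Gamma_n)|\leq b$ for some weights $\lambda,\lambda'$. As $y$ is bounded, eventually this forces $|y|\leq b'$. Thus
\[\tilde T_{g\Gamma_n}(\varphi)=(1_{W'}\tilde T_{g\Gamma_n})(\varphi).\]
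Eventually $1_{W'}\tilde T_{g\Gamma_n}$ is an invariant distribution on all of $\fl_g$, supported in $W'$. It kills $\varphi$ by the choice of $\Lambda_g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
For $g\in\cE_0$, use Theorem~\ref{thm:HC}(iii) to choose functions $\varphi_{g,N}\in C_c(\fl_g/\Lambda_g)$ dual to the $\mu_N$. Given $T\in\cT_n$, let $T'\in\cT_n$ be the difference of the two sides of the asserted identity. By \eqref{eq:diagonal}, eventually $T'_{g\Gamma_n}$ kills each $\varphi_{g,N}$. For fixed $\varphi\in C_c(\fl_g/\Lambda_g)$, Lemma~\ref{lem:nilpotent} applies to $\varphi-\sum_N\mu_N(\varphi)\varphi_{g,N}$, so eventually $T'_{g\Gamma_n}(\varphi)=0$.

For each $g'\in\cE$, choose $h\in H$ and $g\in\cE_0$ with $g'\in hgM$. Let $\Lambda_4\supset\Lambda$ be a lattice containing all the resulting $h\Lambda_g$. Conjugating by $h^{-1}$ and applying Lemma~\ref{lem:descent}(i), we find that for each fixed $Y\in\fh$, eventually
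\begin{equation}\label{eq:vanish}
T'(g'\Gamma_n+Y+\Lambda_4)=0\qquad(g'\in\cE).
\end{equation}
Apply Theorem~\ref{thm:reduction} to $\Lambda_4$, and call the two resulting lattices $\Lambda'$ and $\Lambda_2$. By Lemma~\ref{lem:support}, any coset of $\Lambda_4$ in $\cC+\Lambda_2$ on which $T'$ is non-zero has the form in \eqref{eq:vanish}, with $Y$ in a fixed finite set. So eventually $T'$ vanishes on all such cosets, and hence on $C_c(\fh/\Lambda')$.
\end{proof}

\section{The character formula}\label{sec:character}

Fix a frame in $\fg$. Its elements have finitely many centralizers. Let $\Bbbk\subset\mathbb C$ be the field generated by the algebraic numbers and by the values, on compact open sets, of the nilpotent orbital integrals of these centralizers. This field is countable. We deduce Theorem~\ref{thm:A} from the following more precise statement.

\begin{theorem}\label{thm:character}
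Fix a datum $(\Gamma_n)$ and an integer $m_0$, and let $\Pi_n$ be the set of irreducible representations of $G$ containing $(J_{m_0},\theta_n)$.
\begin{enumerate}[(i)]
\item For each $m$ there is a constant $C$ such that eventually $d_\pi(m)\leq C$ for all $\pi\in\Pi_n$.
\item For each compact semisimple $s$, there are a fixed lattice $L$ and a constant $C$ such that eventually every $\pi\in\Pi_n$ satisfies \eqref{eq:main} with $\Gamma=\Gamma_n$. For $s=1$, the coefficients lie in a fixed finite subset of $\Bbbk$.
\end{enumerate}
\end{theorem}

\subsection{Traces}
Let $s$ be compact and semisimple, put $H=G_s$, and write $\fg=\fh\oplus\fr$ with $\fr=(1-s)\fg$. Let $\cU_s\subset\cU$ be a set $\{Y\in\fh\mid\dist(Y,0)\leq\varepsilon\}$ on which $1-se^Y$ is invertible on $\fr$, with $\cU_1=\cU$. The map $(g,Y)\mapsto gse^Yg^{-1}$ is a submersion on $G\times\cU_s$, so $\Theta_\pi(se^Y)$ is locally integrable on $\cU_s$. Extend this function by zero, and let $T^{\pi,s}$ be its inverse Fourier transform. This is an invariant distribution on $\fh$, and for each lattice $\fa\subset\cU_s$,
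\begin{equation}\label{eq:T}
T^{\pi,s}(X+\fa^*)=\avg_{Y\in\fa}\Theta_\pi(se^Y)\psi(-B(X,Y)).
\end{equation}
By Fourier inversion and Theorem~\ref{thm:HC}(i), the identity \eqref{eq:main} holds on $\fa$ if and only if $T^{\pi,s}=\sum c_O(\pi,s)\mu_O$ on $C_c(\fh/\fa^*)$. Fix a frame $\cC$ in $\fh$, taking the one chosen above if $s=1$.

\begin{lemma}\label{lem:trace}
There is a lattice $\Lambda\subset\fh$ with the following property. Let $(\Gamma_n)$ be any datum in $\fg$ lying in $\cC$, put $\fl=\fh\cap\fm$, and let $\varphi\in C_c(\fl/\Lambda\cap\fl)$. For a suitable choice of the $L^i$, there are fixed $m\leq m'$ such that eventually, for all irreducible $\pi$,
\begin{equation}\label{eq:trace}
T^{\pi,s}_{\Gamma_n}(\varphi)=\sum_ua_u\,\theta_n(u)^{-1}\tr\big(\pi(su)\mid V_\pi(m')\big).
\end{equation}
Here $u$ runs over boundedly many elements of $J_m$, and each $a_u$ is the product of a value of $\varphi$ and an element of a fixed finite set of algebraic numbers. In particular, $|T^{\pi,s}_{\Gamma_n}(\varphi)|\leq Cd_\pi(m')$.
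\end{lemma}

\begin{proof}
Consider one of the finitely many shapes of elements of $\cC$. As $s$ fixes $\cC$ pointwise, it preserves each $\fq^i$. Choose $s$-stable lattices $L^i=(L^i\cap\fh)\oplus(L^i\cap\fr)$. For $Z\in\fr$, define $A\in\fr$ by $s^{-1}A-A=Z$. There is a $c'\geq0$ such that $Z\in\fj_m$ implies $A\in\fj_{m-c'}$. By Lemma~\ref{lem:estimates}, we may choose $m$, depending only on the shape, so large that $\theta_n$ is a character of $J_{m-c'}$, that $\fj_m\cap\fh\subset\cU_s$, and that
\[\Psi(Y+Z)=\log(e^{s^{-1}A}e^Ye^{-A})\qquad(Y\in\fj_m\cap\fh,\ Z\in\fj_m\cap\fr)\]
is a perturbation of the identity on $\fj_m$. Since $s$ fixes $\Gamma_n$, we have
\begin{equation}\label{eq:Psi}
se^{\Psi(Y+Z)}=e^A(se^Y)e^{-A},\qquad\theta_n(e^{\Psi(Y+Z)})=\theta_n(e^Y).
\end{equation}

Apply Lemma~\ref{lem:descent}(ii) in $\fh$, with this $m$ and the lattices $L^i\cap\fh$. It gives lattices $\fb_\fl\subset\fl$ and $\fb\subset\fh$, the first of which depends only on the shape. Choose $\Lambda$ to contain $\fb_\fl$ for every shape. It is then enough to treat $\varphi=1_{Y_0+\fb_\fl}$. Eventually, by \eqref{eq:T},
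\[v_nT^{\pi,s}_{\Gamma_n}(\varphi)=\avg_{Y\in\fb^*}\Theta_\pi(se^Y)\,\theta_n(e^Y)^{-1}\psi(-B(Y_0,Y)).\]
Choose a fixed $m'$ such that $\fj_{m'}\cap\fh\subset\fb^*\subset\fj_m\cap\fh$ and $B(Y_0,\fj_{m'})\subset\fo$. Split the mean into means over the boundedly many cosets $Y_1+(\fj_{m'}\cap\fh)$. On each, the last factor is a constant root of unity of bounded order. The map $\Psi$ fixes $Y_1$, so it preserves $Y_1+\fj_{m'}$ and its measure. With $u=e^{Y_1}$, \eqref{eq:Psi} gives
\[\avg_{Y\in Y_1+(\fj_{m'}\cap\fh)}\Theta_\pi(se^Y)\theta_n(e^Y)^{-1}=\avg_{k\in J_{m'}}\Theta_\pi(suk)\theta_n(uk)^{-1}.\]
The element $su$ normalizes $J_{m'}$ and $\theta_n$, so the right side is $\theta_n(u)^{-1}$ times the trace of $su$ on $V_\pi(m')$. This proves \eqref{eq:trace}. Since $su$ is compact, this trace has absolute value at most $d_\pi(m')$.
\end{proof}

\begin{lemma}\label{lem:exhaust}
Let $(\pi_n)$ be any sequence of irreducible representations of $G$. Along a subsequence, there are a datum $(\Gamma_n)$ and a fixed $m_0$ such that $\pi_n$ contains $(J_{m_0},\theta_n)$.
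\end{lemma}

\begin{proof}
Take $s=1$, $\Lambda$ as in Lemma~\ref{lem:trace}, and $\Lambda_1,\Lambda_2$ as in Theorem~\ref{thm:reduction}. For small $\fa$, we have $T^{\pi_n,1}(\fa^*)=\dim\pi_n^{\exp\fa}$, so $T^{\pi_n,1}$ does not vanish on $C_c(\fg/\Lambda_1)$. Hence $T^{\pi_n,1}(X_n+\Lambda)\neq0$ for some $X_n\in\cC+\Lambda_2$. By Lemma~\ref{lem:extract}, along a subsequence $X_n+\Lambda=\Gamma_n+Y+\Lambda$, for a datum lying in $\cC$ and a fixed $Y$. Now apply Lemmas~\ref{lem:descent}(i) and~\ref{lem:trace}.
\end{proof}

We return to the setting of Theorem~\ref{thm:character}. By Lemma~\ref{lem:trace} and Proposition~\ref{prop:link}, the sets $\cT_n=\{T^{\pi,s}\mid\pi\in\Pi_n\}$ satisfy (H). Theorem~\ref{thm:expansion} therefore gives the identity in \eqref{eq:main}, on a fixed lattice, with
\begin{equation}\label{eq:coefficient}
c_{O(g,N)}(\pi,s)=T^{\pi,s}_{g\Gamma_n}(\varphi_{g,N}).
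\end{equation}
Applying Lemma~\ref{lem:trace} to the conjugate data $(g\Gamma_n)$, we find a fixed $m_1$, depending on $s$, such that eventually
\begin{equation}\label{eq:c-bound}
|c_O(\pi,s)|\leq Cd_\pi(m_1).
\end{equation}
It remains to bound the dimensions.

\subsection{Multiplicities}

\begin{lemma}\label{lem:doubling}
Let $m_1$ be as in \eqref{eq:c-bound} for $s=1$. For every $m$ there is a constant $C$ such that eventually $d_\pi(m)\leq Cd_\pi(m_1)$ for all $\pi\in\Pi_n$.
\end{lemma}

\begin{proof}
We may assume that $m$ is so large that the expansion holds on $\fj_m$. Then
\[d_\pi(m)=T^{\pi,1}(\Gamma_n+\fj_m^*)=\sum_Oc_O(\pi,1)\,\mu_O(\Gamma_n+\fj_m^*).\]
Write $O=G(\Gamma_n+N)$, with $N$ a nilpotent orbit in $\fm$. By Lemma~\ref{lem:descent}(ii) and \eqref{eq:diagonal}, eventually $\mu_O(\Gamma_n+\fj_m^*)\leq\mu_O(\Gamma_n+\fb)=v_n\mu_N(\fb_\fm)$, which is bounded. The lemma follows from \eqref{eq:c-bound}.
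\end{proof}

For the opposite comparison we follow \cite{Ber74}. We use the fact that a commutative algebra generated by $k\geq1$ operators on a $d$-dimensional complex vector space has dimension at most $d^{2-2^{1-k}}$ \cite[Lemma 4.10]{BZ76}.

\begin{lemma}\label{lem:bernstein}
For each $m_1$, there are fixed $m_2$, $C$ and $\varepsilon\in(0,1]$ such that eventually $d_\pi(m_1)^2\leq Cd_\pi(m_2)^{2-\varepsilon}$ for all irreducible $\pi$.
\end{lemma}

\begin{proof}
Let $S$ be a maximal split torus of $M$. We may assume that each $L^i$ is the sum of its intersections with the weight spaces of $S$. Write $P_m$ for the projector $\avg_{k\in J_m}\theta_n(k)^{-1}\pi(k)$ onto $V_\pi(m)$. Since $\pi$ is irreducible, the operators $P_{m_1}\pi(g)P_{m_1}$, for $g\in G$, span $\End V_\pi(m_1)$.

Put $\fa=\varpi^{m_1}L^0\oplus(\fj_{-m_1-c}\cap\fq)$. By Lemma~\ref{lem:estimates}(i) and the smallness of $\fj_{m_1}$, eventually $\fa$ is small. The group $\exp\fa$ contains $J_{m_1}$ with bounded index. If $P_{m_1}\pi(g)P_{m_1}\neq0$, then $g$ intertwines $\theta_n$. By \eqref{eq:intertwine} and Lemmas~\ref{lem:descent}(ii) and~\ref{lem:conjugacy}(ii), eventually this implies $g\in\exp(\fa)M\exp(\fa)$.

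By the Cartan decomposition, there is a compact set $\Omega\subset M$ such that $M$ is the union of the sets $\Omega\lambda(\varpi)\Omega^{-1}$, for $\lambda\in X_*(S)$. Cover $\Omega$ by finitely many cosets $\exp(\varpi^{m_1}L^0)u$, with $u\in\Omega$. Then $\exp(\fa)\Omega\subset J_{m_1}Z_n$, where $Z_n$ is a set of boundedly many elements $xu$ with $x\in\exp\fa$. So $\End V_\pi(m_1)$ is spanned by the operators
\[P_{m_1}\pi(z)\,\pi(\lambda(\varpi))\,\pi(z')^{-1}P_{m_1}\qquad(z,z'\in Z_n,\ \lambda\in X_*(S)).\]
Each $u$ fixes $\Gamma_n$ and preserves every $\fq^i$. Each $x$ preserves $\fa$ and satisfies $(x-1)\fa\subset[\fa,\fa]$, and $B(\Gamma_n,[\fa,\fa])$ is bounded. Hence there is a fixed $m_2$ such that, for all $z\in Z_n$, we have ${}^zJ_{m_2}\subset J_{m_1}$ and ${}^z\theta_n=\theta_n$ on this subgroup. In the operators above, we may therefore replace $\pi(\lambda(\varpi))$ by
\[Q_\lambda=P_{m_2}\pi(\lambda(\varpi))P_{m_2}.\]

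The non-zero weights of $S$ on $\fg$ cut $X_*(S)\otimes\mathbb R$ into finitely many closed chambers. Fix one, and let $\fg=\fn^+\oplus\fg^S\oplus\fn^-$ be the corresponding decomposition. The lattice $\fj_{m_2}$ decomposes accordingly, so $P_{m_2}=P^+P^0P^-$, where the factors are the analogous means over the three subgroups. The character $\theta_n$ is trivial on the two unipotent subgroups, because $\Gamma_n\in\fg^S$. For $\lambda,\lambda'$ in the chamber, $\lambda(\varpi)$ maps $\fj_{m_2}\cap\fn^+$ into itself, $\lambda'(\varpi)^{-1}$ maps $\fj_{m_2}\cap\fn^-$ into itself, and both centralize $\fg^S$. It follows that $Q_\lambda Q_{\lambda'}=Q_{\lambda+\lambda'}$.

The lattice points of the chamber form a finitely generated monoid. Thus the corresponding $Q_\lambda$ span a commutative algebra of operators on $V_\pi(m_2)$ with a fixed number of generators, and its dimension is at most $d_\pi(m_2)^{2-\varepsilon}$. Summing over the chambers and over $z,z'$ gives the result.
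\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:character}]
The last two lemmas give $d_\pi(m_1)^2\leq Cd_\pi(m_1)^{2-\varepsilon}$, so $d_\pi(m_1)$ is bounded. Now (i) follows from Lemma~\ref{lem:doubling}, and the bound in (ii) from \eqref{eq:c-bound}.

Let $s=1$. The dual functions $\varphi_{g,N}$ may be chosen with values in $\Bbbk$. In \eqref{eq:trace}, the map $u\mapsto\theta_n(u)^{-1}\pi(u)$ is a representation on $V_\pi(m')$ of $J_m/J_{m'}$. The dimension of the space and the order of the group are bounded, so the traces lie in a fixed finite set of algebraic numbers. The last assertion follows from \eqref{eq:coefficient}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Write $\Bbbk$ as an increasing union of finite sets $\Bbbk_n$. If the theorem is false, then for each $n$ some $\pi_n$ violates its conclusion for the lattice $\varpi^nL_0$, the constant $n$ and the set $\Bbbk_n$. By Lemma~\ref{lem:exhaust}, Theorem~\ref{thm:character} applies to a subsequence of the $\pi_n$, with the same datum for all $s\in\Sigma$. For large $n$ this is a contradiction.
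\end{proof}

\section{Branching rules}\label{sec:branching}

We use Howe's orbit method in the following form, which is valid for all $p$; see \cite[Theorem 1.1]{How77a}, \cite[\S17]{HC99} and \cite[\S2]{BS08}. Let $L$ be a lattice such that $\frac12L$ is small. For each irreducible representation $\tau$ of $\exp L$, there is an $X_\tau\in\fg$ such that the functions $\tr\tau(e^Y)$ and $(\dim\tau)\psi(B(X_\tau,Y))$ on $L$ have the same mean under conjugation by $\exp(\frac12L)$.

Write $T^\pi=T^{\pi,1}$. Since $\Theta_\pi$ is invariant, \eqref{eq:T} gives $[\pi:\tau]=(\dim\tau)T^\pi(X_\tau+L^*)$. Thus Theorem~\ref{thm:B}(i) follows from Theorem~\ref{thm:A}.

Now fix a compact open subgroup $K$, and keep the notation of Theorem~\ref{thm:character}.

\begin{theorem}\label{thm:branching}
\leavevmode
\begin{enumerate}[(i)]
\item There is a constant $C$ such that eventually $[\pi:\tau]\leq C\dim\tau/\Delta(\Gamma_n)$, for all $\pi\in\Pi_n$ and all irreducible representations $\tau$ of $K$.
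\item For each $\varepsilon>0$, there are a fixed $m$ and a fixed finite set $\cF\subset G$ such that eventually the following holds. If $[\pi:\tau]\geq\varepsilon\dim\tau/\Delta(\Gamma_n)$ for some $\pi\in\Pi_n$, then for some $g\in\cF$ one has ${}^gJ_m\subset K$ and $\tau$ contains ${}^g\theta_n$.
\end{enumerate}
\end{theorem}

The proof rests on two lemmas. The first is where the positivity in Theorem~\ref{thm:reduction} is used.

\begin{lemma}\label{lem:domination}
There are a fixed lattice $\Lambda_1$ and constants $b,C$ such that eventually, for all $\pi\in\Pi_n$ and $X\in\fg$,
\[|T^\pi(X+\Lambda_1)|\leq C\Delta(\Gamma_n)^{-1}\vol\big(W_n\cap(X+\Lambda_1)\big),\]
where $W_n=\{X\in\fg\mid\dist_{\ad}(X,\Gamma_n)\leq b\}$.
\end{lemma}

\begin{proof}
Take $\Lambda$ from Lemma~\ref{lem:trace}, $\Lambda_1,\Lambda_2$ from Theorem~\ref{thm:reduction}, and $\Lambda_3$ from Lemma~\ref{lem:support}. A coset of $\Lambda$ in $\cC+\Lambda_2$ on which $T^\pi$ is non-zero has the form $g\Gamma_n+Y+\Lambda$, with $g\in\cE$ and $Y\in\Lambda_3/\Lambda$. It lies in $W_n$ for a suitable $b$, by Lemma~\ref{lem:eigen}. The value of $T^\pi$ on it is at most $C/\Delta(\Gamma_n)$ in absolute value, by Lemma~\ref{lem:descent}(i), Lemma~\ref{lem:trace} and Theorem~\ref{thm:character}(i). So the asserted inequality holds for all cosets of $\Lambda$ in $\cC+\Lambda_2$. Both $T^\pi$ and $1_{W_n}\,dX$ are invariant, and Theorem~\ref{thm:reduction} extends the inequality to all cosets of $\Lambda_1$.
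\end{proof}

The second lemma says that the eigenvalues cannot be nearly constant on a substantial part of a coset, unless the coset is close to a frame. It plays the part taken in \cite{Pas05,LN19b} by the perturbation of a simple character.

\begin{lemma}\label{lem:stable}
Let $\Lambda$ be a lattice and $b,\delta>0$. Let $\mathscr X$ be the set of $X\in\fg$ such that
\[\vol\{E\in\Lambda\mid\dist_{\ad}(X+E,X)\leq b\}\geq\delta.\]
Then $\mathscr X\subset\Omega(\cC+\Lambda')$, for some compact set $\Omega\subset G$ and some lattice $\Lambda'$.
\end{lemma}

\begin{proof}
We use induction on $\dim\fg$. The conclusion does not depend on the frame, and enlarging $\Lambda$ enlarges $\mathscr X$. So we may split off the centre and assume that $\fg$ is semisimple. Let $\kappa$ be the Killing form, and put $\rho(X)=\dist_{\ad}(X,0)$. If $E\in\Lambda$ and $\dist_{\ad}(X+E,X)\leq b$, then
\[|\kappa(X+E,X+E)-\kappa(X,X)|\leq b\max(b,\rho(X)),\]
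and hence $|\kappa(X,E)|\leq C\max(1,\rho(X))$. For $X\in\mathscr X$, this last inequality defines a subgroup of $\Lambda$ of bounded index. Therefore $\|X\|\leq C\max(1,\rho(X))$ on $\mathscr X$.

Apart from a bounded set, $\mathscr X$ is thus contained in the union of the $\varpi^{-r}\omega$ for large $r$, where $\omega$ is a compact set without nilpotent elements. Cover $\omega$ by finitely many conjugates of sets $\gamma+\fb$, where $(\gamma,\fb)$ is a chart, $\gamma\neq0$, and $\rho<R_1(\gamma)$ on $\fb_\fm$. After conjugating and enlarging $\Lambda$, it is enough to consider $X\in\mathscr X\cap\varpi^{-r}(\gamma+\fb)$, with $\Lambda=\varpi^j\fb$ and $r$ large.

Put $\Gamma=\varpi^{-r}\gamma$ and write $X=\Gamma+\Phi(Y+Z)$. The map $\Gamma+\Phi$ carries $Y+Z+\Lambda$ onto $X+\Lambda$, preserving measure, and $\Gamma+\Phi(Y'+Z')$ is conjugate to $\Gamma+Y'$. The eigenvalues of $\ad(\Gamma+Y')$ have absolute value less than $q^rR_1(\gamma)$ on $\fm$, and at least $q^rR_1(\gamma)$ on $\fq$. Once $q^rR_1(\gamma)>b$, a matching of eigenvalues within distance $b$ respects these two groups. Hence $Y$ lies in the set analogous to $\mathscr X$ for $\fm$, with parameters $\Lambda\cap\fm$, $b$ and $\delta/\vol(\Lambda\cap\fq)$. We conclude by induction, since $X=e^{A(Z)}(\Gamma+Y)$, with $A(Z)\in L_0$ and $\Gamma$ central in $\fm$.
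\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:branching}]
Choose a $K$-stable lattice $L$ such that $\frac12L$ is small, $\exp(\frac12L)\subset K$ and $L^*\supset\Lambda_1$. Lemma~\ref{lem:domination} then holds for cosets of $L^*$. By the orbit method, each irreducible representation $\tau$ of $K$ satisfies
\[\tr\tau(e^Y)=\sum_{X\in\fg/L^*}a_X(\tau)\psi(B(X,Y))\qquad(Y\in L),\]
where the $a_X(\tau)$ are non-negative, $K$-invariant in $X$, and have sum $\dim\tau$. Consequently $T^\pi(X+L^*)=\sum_\tau[\pi:\tau]a_X(\tau)\geq0$, and
\[[\pi:\tau]\leq\dim\Hom_{\exp L}(\tau,\pi)=\sum_Xa_X(\tau)T^\pi(X+L^*).\]
Together with Lemma~\ref{lem:domination}, this proves (i).

Under the hypothesis of (ii), there is a coset with $a_X(\tau)>0$ and $T^\pi(X+L^*)\geq\varepsilon/\Delta(\Gamma_n)$. It meets $W_n$ in a set of volume at least $\varepsilon/C$, and we may take $X\in W_n$. By Lemma~\ref{lem:stable}, $X=kX'$ with $k\in\Omega$ and $X'\in\cC+\Lambda'$, for fixed $\Omega$ and $\Lambda'$. Let $\Lambda''$ be a fixed lattice containing $\Lambda'$, $\Omega^{-1}L^*$ and the lattice of Lemma~\ref{lem:trace}. By positivity,
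\[T^\pi(X'+\Lambda'')=T^\pi(X+k\Lambda'')>0.\]
Lemma~\ref{lem:support} now shows that $X'$ is at bounded distance from $\cE\Gamma_n$.

Choose a finite set $\cF$ with $\Omega\cE\subset K\cF$. Replacing $X$ by a $K$-conjugate, we have $X\in g(\Gamma_n+\Lambda''')$, for some $g\in\cF$ and a fixed lattice $\Lambda'''$. Fix $m$ so large that $\fj_m^*\supset\Lambda'''$ and $g\fj_m\subset L$ for all $g\in\cF$. The multiplicity of ${}^g\theta_n$ in $\tau|_{{}^gJ_m}$ is the sum of the coefficients of $\tau$ over $g(\Gamma_n+\fj_m^*)/L^*$. It is therefore at least $a_X(\tau)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}(ii)]
Suppose that $\pi_n$ violates the bound for $C=n$. By Lemma~\ref{lem:exhaust}, we may assume that $\pi_n\in\Pi_n$ and $J_{m_0}\subset K$. Then $\pi_n|_K$ shares a component with $\Ind_{J_{m_0}}^K\theta_n$, and this component has dimension at most $[K:J_{m_0}]\leq C\Delta(\Gamma_n)$. This contradicts Theorem~\ref{thm:branching}(i).
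\end{proof}

\section{Implications for the unicity of types}\label{sec:unicity}

We need three standard facts.

First, let $\fs$ be an inertial class. The representations parabolically induced from the unramified twists of a cuspidal pair in $\fs$ all have the same restriction to any compact open subgroup, and one of them, which we call $\pi_\fs$, is irreducible \cite[VI.8.5]{Ren10}. So the restriction to a compact open subgroup of any irreducible representation of inertial support $\fs$ embeds in that of $\pi_\fs$.

Second, there is a positive measure $\nu$ on the tempered dual such that $f(1)=\int\tr\pi(f)\,d\nu(\pi)$ for all $f\in C_c^\infty(G)$. This is the Plancherel formula \cite{Wal03}.

Third, the orbital integrals of an idempotent of the Hecke algebra $C_c^\infty(G)$ vanish at regular semisimple elements which are not compact. This is the abstract Selberg principle \cite{BB92}.

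\begin{proof}[Proof of Theorem~\ref{thm:C}]
The condition on $g$ in (iii) depends only on $Kg$, and $K\backslash G$ is countable. As in the proof of Theorem~\ref{thm:A}, it is therefore enough to show that every sequence $(\fs_n)$ has a subsequence along which the conclusions hold with fixed $C$ and $\cF$. Put $\pi_n=\pi_{\fs_n}$. By Lemma~\ref{lem:exhaust}, we may assume that $\pi_n$ contains $(J_{m_0},\theta_n)$, for some datum. We will take $(J,\theta)=(J_m,\theta_n)$ for a fixed large $m$.

We claim that, after increasing $m_0$ by a fixed amount, eventually every irreducible representation of inertial support $\fs_n$ contains $(J_{m_0},\theta_n)$. Otherwise there are, along a subsequence, representations $\pi'_n$ of inertial support $\fs_n$ and integers $k_n\to\infty$ such that $\pi'_n$ does not contain $(J_{k_n},\theta_n)$. By Lemma~\ref{lem:exhaust}, we may assume that $\pi'_n$ contains $(J'_{m'},\theta'_n)$ for a second datum. Then so does $\pi_n$, and Proposition~\ref{prop:link} gives a contradiction. The claim and Theorem~\ref{thm:character}(i) prove (i) for every fixed $m\geq m_0$.

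Suppose that $(K,\tau)$ is $\fs_n$-typical. Then, for \emph{every} irreducible representation $\pi$ of $G$,
\[[\pi:\tau]\leq[\pi_n:\tau]\,d_\pi(m_0).\]
Indeed, the left side is zero unless $\pi$ has inertial support $\fs_n$, and in that case $[\pi:\tau]\leq[\pi_n:\tau]$ and $d_\pi(m_0)\geq1$. Integrating against $\nu$ yields
\[\frac{\dim\tau}{\vol(K)}\leq\frac{[\pi_n:\tau]}{\vol(J_{m_0})}\leq C\,[\pi_n:\tau]\,\Delta(\Gamma_n).\]
Theorem~\ref{thm:branching}(ii) now gives (iii), for a fixed $m\geq m_0$ and a fixed $\cF$.

For (ii), let $\Pi_n$ be the set of irreducible representations containing $(J_m,\theta_n)$. For each compact semisimple $s$, Theorem~\ref{thm:character}(ii) provides a fixed lattice $L_s$. There are finitely many conjugacy classes of maximal tori $T$ in $G$, and the maximal compact subgroup of each $T$ is covered by finitely many sets $s\exp(L_s\cap\ft)$ with $s\in T$. So eventually the characters of the members of $\Pi_n$, restricted to the compact regular semisimple elements, span a space of bounded dimension.

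On the other hand, these restrictions are linearly independent for representations $\sigma_1,\dots,\sigma_k$ with distinct inertial supports. To see this, choose a compact open subgroup $K'$ with $\sigma_i^{K'}\neq0$ for all $i$. Let $f_i$ be the component of the idempotent $1_{K'}/\vol(K')$ in the Bernstein block of $\sigma_i$ \cite{Ber84}. Then $f_i$ is an idempotent, and $\tr\sigma_j(f_i)\neq0$ exactly when $i=j$. By the Selberg principle and the Weyl integration formula, $\tr\sigma_j(f_i)$ is a linear functional of the restriction of $\Theta_{\sigma_j}$ to compact elements. This gives the independence, and hence (ii).

Finally, every irreducible representation of $K$ occurs in an irreducible quotient of its compact induction to $G$. So every $\fs$-typical $\tau$ occurs in $\pi_\fs$. By (i) and (iii), the sum of $[\pi_\fs:\tau]$ over all such $\tau$ is at most $C|\cF|$.
\end{proof}

\end{document}
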